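# Dynkin's problem on σ-moderate solutions: rough domains, general absorption, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynkin and Kuznetsov asked whether every positive solution of $Lu+\psi(u)=0$ is an increasing limit of solutions with harmonic majorants. The classification of solutions by their boundary trace depends on this question. We answer it affirmatively in every Gromov hyperbolic domain with a Hardy inequality, hence in all Lipschitz, NTA and simply connected planar domains. The coefficients of $L$ need only be measurable, and we only require that $\psi(s)/s^p$ be nondecreasing for some $p>1$. We prove the same for parabolic equations in $\mathbb R^N\times(0,T)$. For general domains the answer is negative: for every $N\ge2$ and $q>1$ we give a counterexample for $\Delta u=u^q$ in a bounded John domain.

## 1. Introduction

A *solution* is a nonnegative continuous weak solution of
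$$Lu+\psi(u)=0\quad\text{in }E. \tag{1}$$
It is *moderate* if $u\le h$ for some $h$ with $Lh=0$ in $E$. It is *σ-moderate* if it is the limit of an increasing sequence of moderate solutions.

Dynkin and Kuznetsov [DK, D1] classified σ-moderate solutions by a fine boundary trace and asked whether all solutions are σ-moderate.

**Previous results.** For $\Delta u=u^q$ in a bounded smooth domain, the answer is yes. This was proved by Le Gall [LG] and Marcus–Véron [MV1] in subcritical cases, by Mselati [Ms] for $q=2$, by Dynkin [D2] for $q\le2$, and by Marcus [M] for all $q$ in $C^2$ domains. Gkikas and Véron [GV] proved the analogue for $\partial_tu-\Delta u+u^q=0$ in $\mathbb R^N\times(0,\infty)$.

In Lipschitz domains, Marcus and Véron [MV2] classified the solutions when $q$ is subcritical and every boundary point has a tangent cone. Ancona and Marcus [AM] characterized the moderate solutions for convex nonlinearities, and gave a condition under which a solution dominates a nonzero moderate one. They describe this as a first step toward extending [M] to Lipschitz domains and general nonlinearities. To my knowledge both extensions have remained open, as has the question for arbitrary domains.

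**Setting.** The function $\psi:[0,\infty)\to[0,\infty)$ is continuous and positive on $(0,\infty)$, and
$$\psi(s)/s^p\ \text{ is nondecreasing on }(0,\infty)\text{ for some }p>1. \tag{2}$$
Put $\Phi(s)=\psi(s)/s$ and $\Phi(0)=0$. We assume neither convexity nor a doubling condition. Examples are sums of powers, $e^s-1-s$ and $\sinh s-s$.

Let $A$ be a measurable symmetric matrix field with $M^{-1}I\le A\le MI$. We consider two cases.

**(E)** $E=\Omega\subsetneq\mathbb R^N$ is a domain, $N\ge2$, and $d(x)=\operatorname{dist}(x,\partial\Omega)$. The quasihyperbolic metric $k_\Omega$, with length element $|dx|/d(x)$, is Gromov hyperbolic. The operator is $L=-\operatorname{div}(A\nabla)+V_0$, where $|V_0|\le M/d^2$ and, for some $\kappa>0$,
$$\int A\nabla\varphi\cdot\nabla\varphi+V_0\varphi^2\ \ge\ \kappa\int\varphi^2/d^2\qquad(\varphi\in C_c^\infty(\Omega)). \tag{3}$$

**(P)** $E=\mathbb R^N\times(0,T)$, $0<T\le\infty$, and $L=\partial_t-\operatorname{div}(A(x,t)\nabla)$.

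For $V_0\ge0$, the hyperbolicity and (3) hold in every bounded Lipschitz or NTA domain and in every simply connected domain $\Omega\subsetneq\mathbb R^2$ [BHK, A1]. In these domains (E) also covers $-\Delta-\mu/d^2$ for $\mu$ below the Hardy constant. The equation $\Delta u=e^u-1$ in a bounded domain corresponds to $L=-\Delta+1$.

**Theorem A.** *In cases (E) and (P), every solution of (1) is σ-moderate.*

*In case (E) the approximation is uniform. For every solution $u$, point $x_0$ and $\varepsilon\in(0,\frac12)$, there are a solution $v\le u$ and an $L$-harmonic function $h\ge v$ with*
$$v(x_0)\ge(1-\varepsilon)u(x_0),\qquad h(x_0)\le\varepsilon^{-C}u(x_0).$$
*Here $C$ depends only on $N,M,\kappa,p$ and the hyperbolicity constant.*

**Corollary B.** *In case (E), every solution is uniquely determined by its fine trace.*

Section 6 gives the precise statement. It also characterizes the removable boundary sets of Lipschitz domains.

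The geometric hypothesis in (E) cannot be dropped.

**Theorem C.** *For every $N\ge2$ and $q>1$ there is a bounded John domain in $\mathbb R^N$, satisfying Hardy's inequality, in which $\Delta u=u^q$ has a positive solution that is not σ-moderate.*

We do not treat nonlinearities such as $s\log^a(1+s)$, which violate (2), or the lateral boundary of a parabolic cylinder.

**Method.** As in Marcus [M], we regard $u$ as a solution of a Schrödinger equation with a Hardy-type potential and use Ancona's theory. We use no capacities or superprocesses. Instead we maximize $v(x_0)-\lambda h(x_0)$ over approximate solutions $v\le u$ with majorant $h$. The optimality condition and a reverse Hölder inequality for Green functions show that the penalty costs only $O(\lambda^\delta)$.

## 2. Preliminaries

We use the De Giorgi–Nash–Moser estimates and the comparison principle freely. In Sections 2 and 3, the letters $x,y$ denote points of $E$ in both cases. In case (P) we put $d=\sqrt t$.

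The first lemma is a Keller–Osserman estimate; compare the appendix of [AM]. Let $Q_r$ be the ball of radius $r$ centred at $x$, or the backward parabolic cylinder of radius $r$ with top centre $x$.

**Lemma 1.** *Let $z\ge0$ be a continuous subsolution of (1) near $\overline{Q_r}$, with $|V_0|\le M/r^2$ there. Then $\Phi(z(x))\le C/r^2$, where $C=C(N,M,p)$. In particular, every solution satisfies $\Phi(u)\le M_1/d^2$ with $M_1=M_1(N,M,p)$.*

*Proof.* Rescale to $r=1$. Let $0<a<z(x)$ and $\mu=\Phi(a)/2$. It suffices to bound $\mu$, so assume $\mu\ge M$. Let $L_0$ be the principal part of $L$. By (2), the function $w=(z/a-1)^+$ satisfies
$$L_0w+\mu(1+w)^p1_{\{w>0\}}\le0 .$$
Test with $w\eta^j$, where $0\le\eta\le1$ is a cutoff and $j=2(p+1)/(p-1)$. This gives
$$\mu\int(w+w^{p+1})\eta^j\le C\int w^2\eta^{j-2}\big(|\nabla\eta|^2+|\partial_t\eta|\big). \tag{4}$$
Hölder's inequality and the local maximum estimate yield $\sup_{Q_{1/2}}w\le C\mu^{-1/(p-1)}$.

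For $\varrho\le\frac12$, the $L^1$–$L^\infty$ estimate for subsolutions and (4) give
$$\sup_{Q_{\varrho/2}}w\le\frac C{|Q_\varrho|}\int_{Q_{3\varrho/4}}w\le\frac C{\mu\varrho^2}\Big(\sup_{Q_\varrho}w\Big)^2 .$$
Thus $n(\varrho)=(\mu\varrho^2)^{-1}\sup_{Q_\varrho}w$ satisfies $n(\varrho/2)\le C_1n(\varrho)^2$. If $\mu$ exceeds a constant depending on $N,M,p$, then $C_1n(\frac12)\le1$. The sequence $n(2^{-i})$ is then bounded, so $w(x)=0$. This contradicts $a<z(x)$. ∎

For $0\le V\le C/d^2$, let $G^V$ be the Green function of $L+V$, or its fundamental solution in case (P). Write $G=G^0$ and $G^Vf=\int G^V(\cdot,y)f(y)\,dy$.

In case (E), the *energy class* is the completion of $C_c^\infty(\Omega)$ under the norm $(\int|\nabla\varphi|^2+\varphi^2/d^2)^{1/2}$. The form of $L$ is bounded and coercive there. In case (P), the energy class consists of the functions in $L^2_{\rm loc}((0,T);H^1(\mathbb R^N))$ that vanish for small $t$.

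Fix a solution $u$ and set $\beta(x,s)=\psi(\min(s^+,u(x)))$. This is nondecreasing in $s$ and at most $M_1s^+/d^2$. By monotone operator theory, for each bounded compactly supported $f\ge0$ the equation
$$Lv+\beta(x,v)=f$$
has a unique energy solution $v_f\ge0$, which increases with $f$. Energy solutions are limits of solutions with zero boundary data in an exhaustion of $E$, so they lie below every nonnegative supersolution. If $v_f\le u$, then
$$Lv_f+\psi(v_f)=f,\qquad v_f=G^{\Phi(v_f)}f\le Gf. \tag{5}$$

**Lemma 2.** *Let $x_0\in E$ and $\varepsilon>0$. There are bounded compactly supported functions $\bar f_n\ge0$, whose supports leave every compact subset of $E$, such that*
$$v_{\bar f_n}\le u,\qquad v_{\bar f_n}(x_0)\ge u(x_0)-2\varepsilon .$$
*In case (P), the supports lie in $B\times(0,2/n]$ for a fixed ball $B$.*

*Proof.* For a compact set $S\subset E$ and $j>0$, let $w_j$ be the energy solution of
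$$Lw+\beta(x,w)=j1_S(u-w).$$
By comparison, $0\le w_j\le u$. Hence $w_j=v_{\bar f}$ with $\bar f=j1_S(u-w_j)\ge0$. Since $\Phi$ is nondecreasing, $\psi$ is superadditive. So $z_j=u-w_j$ satisfies
$$Lz_j+\psi(z_j)+j1_Sz_j\le0,\qquad0\le z_j\le u .$$
Caccioppoli's inequality bounds $j\int_Sz_j^2$ independently of $j$. The local maximum estimate then gives $z_j\to0$ locally uniformly in the interior of $S$.

In case (E), take a smooth exhaustion $D_n\ni x_0$. Let $S$ be a compact neighbourhood of $\partial D_n$ disjoint from $\overline{D_{n-1}}$. The maximum principle in $D_n$ gives $z_j(x_0)\to0$.

In case (P), write $x_0=(a,t_0)$. For large $n$, take $S=\overline B(a,R+2)\times[\frac1{2n},\frac2n]$. For large $j$ we have $z_j<\varepsilon$ near $\overline B(a,R+1)\times\{1/n\}$. Put $A=I$ for $t\le0$. Then $(z_j-\varepsilon)^+1_{\{t>1/n\}}$ is a subsolution in $B(a,R+1)\times(-\infty,T)$. If $R$ is so large that $C/R^2<\Phi(\varepsilon)$, Lemma 1 gives $z_j(x_0)\le2\varepsilon$. ∎

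## 3. Proof of Theorem A

The linear input is the following reverse Hölder inequality, proved in Sections 4 and 5.

**Proposition 3.** *Let $\rho>1$. There is $\delta\in(0,1)$ such that every measurable $V$ with $0\le V\le M_1/d^2$ satisfies*
$$\frac{G^V(x,y)}{G(x,y)}\ \ge\ e^{-1}\left(\frac{G^{\rho V}(x,y)}{G(x,y)}\right)^{1-\delta} \tag{6}$$
*in the following ranges.*

- *In case (E), for $k_\Omega(x,y)\ge3$. Here $\delta$ depends only on $N,M,M_1,\kappa,\rho$ and the hyperbolicity constant.*
- *In case (P), for $x=(a,t)$ and $y=(a',t')$ with $t'<t$ and $|a-a'|\le R\sqrt{t-t'}$. Here $\delta$ depends only on $N,M,M_1,\rho,R$.*

Put $\rho=(1+p)/2$ and define $\theta\in(0,1)$ by $p(1-\theta)^{p-1}=\rho$. Fix $x_0$ and $\varepsilon$, and let $\bar f=\bar f_n$ come from Lemma 2. For large $n$, (6) holds for $x=x_0$ and all $y\in\operatorname{supp}\bar f$, with $\delta$ independent of $n$.

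For $\lambda>0$ define
$$F(\lambda)=\max_{0\le f\le\bar f}\big\{v_f(x_0)-\lambda\,Gf(x_0)\big\}.$$
The admissible set is weak-* compact in $L^\infty$. By energy estimates, interior Hölder estimates and uniqueness, $f\mapsto v_f(x_0)$ is weak-* continuous on it. So the maximum is attained. All admissible $f$ satisfy $v_f\le u$, so (5) applies to them.

**Step 1: the optimality condition.** Let $f=f_\lambda$ be a maximizer, and put $V=\Phi(v_f)\le M_1/d^2$. We claim that
$$G^{\rho V}(x_0,\cdot)\ge\lambda\,G(x_0,\cdot)\quad\text{a.e. on }\{f>0\}. \tag{7}$$

Let $Z$ be the set where the inequality fails, and put $g=f-\theta f1_Z$. Since $\psi((1-\theta)s)\le(1-\theta)\psi(s)$, comparison gives $(1-\theta)v_f\le v_g\le v_f$. Where $v_f>0$, put $r=v_g/v_f\in[1-\theta,1]$. By (2),
$$\psi(v_f)-\psi(v_g)\ge(1-r^p)\psi(v_f)\ge\rho(1-r)\psi(v_f)=\rho V(v_f-v_g).$$
Hence $(L+\rho V)(v_f-v_g)\le\theta f1_Z$, and so $v_f-v_g\le\theta\,G^{\rho V}(f1_Z)$. Since $f$ is a maximizer,
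$$0\le(v_f-v_g)(x_0)-\lambda\,G(f-g)(x_0)\le\theta\int_Z\big(G^{\rho V}-\lambda G\big)(x_0,y)f(y)\,dy .$$
The bracket is negative on $Z$. Thus $f=0$ a.e. on $Z$, which proves (7).

**Step 2: the size of the majorant.** By (5), (6) and (7),
$$u(x_0)\ge v_f(x_0)=G^Vf(x_0)\ge e^{-1}\lambda^{1-\delta}Gf(x_0).$$
Therefore
$$Gf_\lambda(x_0)\le e\,\lambda^{\delta-1}u(x_0). \tag{8}$$

**Step 3: the loss.** Using $f_\lambda$ as a competitor for $F(2\lambda)$ gives
$$F(\lambda)-F(2\lambda)\le\lambda\,Gf_\lambda(x_0)\le e\,\lambda^\delta u(x_0).$$
Sum this over $\lambda/2,\lambda/4,\dots$. Since $F(0+)=v_{\bar f}(x_0)$, we obtain
$$v_{f_\lambda}(x_0)\ge F(\lambda)\ge u(x_0)-2\varepsilon-\frac{e\,\lambda^\delta}{2^\delta-1}\,u(x_0). \tag{9}$$

**Step 4: passage to the limit.** Fix $\lambda$ and let $n\to\infty$. Write $v_n=v_{f_\lambda}$ and $h_n=Gf_\lambda$, so that $v_n\le\min(u,h_n)$. On each compact set, for large $n$, the function $v_n$ solves (1) and $Lh_n=0$.

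The $h_n$ are locally bounded uniformly in $n$. In case (E), this follows from (8) and Harnack's inequality. In case (P), the Gaussian lower bound [Ar] and (8) bound $\int f_\lambda$, and the Gaussian upper bound then bounds $h_n$.

Along a subsequence, $v_n\to v$ and $h_n\to h$, where $v$ solves (1), $Lh=0$ and $v\le\min(u,h)$. Estimates (8) and (9) pass to $h$ and $v$. Since $\varepsilon$ and $\lambda$ are arbitrary,
$$u(x_0)=\sup\{v(x_0):v\le u,\ v\text{ moderate}\}. \tag{10}$$
In case (E), $\delta$ does not depend on $u$, $x_0$ or $\varepsilon$. So (8) and (9) also give the quantitative assertion.

**Step 5: an increasing sequence.** Let $v_1,v_2\le u$ be solutions with $L$-harmonic majorants $h_1,h_2$. Solve (1) in an exhaustion of $E$ with boundary data $\max(v_1,v_2)$, and pass to a limit. This gives a solution between $\max(v_1,v_2)$ and $\min(u,h_1+h_2)$. So the moderate solutions below $u$ form an upward directed family.

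Apply (10) on a countable dense set. We get an increasing sequence of moderate solutions whose limit is a solution equal to $u$ on that set, and hence everywhere. ∎

## 4. Proof of Proposition 3 in case (E)

In both cases, put
$$\Lambda(s)=-\log\frac{G^{sV}(x,y)}{G(x,y)} .$$
The resolvent identity gives
$$\Lambda'(s)=\int\frac{G^{sV}(x,z)\,G^{sV}(z,y)}{G^{sV}(x,y)}\,V(z)\,dz. \tag{11}$$
It is enough to prove
$$\Lambda'(s)\le C\big(\Lambda'(s')+1\big)\qquad\text{for all }s,s'\in[0,\rho]. \tag{12}$$
Indeed, averaging over $s\in[0,1]$ and $s'\in[1,\rho]$ gives $\Lambda(1)\le C'(\Lambda(\rho)-\Lambda(1)+1)$. With $\delta=1/(1+C')$, this implies $\Lambda(1)\le(1-\delta)\Lambda(\rho)+1$, which is (6).

Now assume (E). All constants below are uniform in $V$ and $s\in[0,\rho]$. Put
$$d\mathfrak m=d^{-N}dz,\qquad W=d^2V\le M_1,\qquad g_s(a,b)=\big(d(a)d(b)\big)^{(N-2)/2}G^{sV}(a,b).$$
By (3), the operator $\mathcal G_s$ with kernel $g_s$ has norm at most $1/\kappa$ on $L^2(\mathfrak m)$.

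We use the following known result.

**Ancona's inequality** ([A2]; see [KL, §5] for the uniformity of the constants). *Suppose $z$ lies within $k_\Omega$-distance $R$ of a geodesic from $a$ to $b$, and the three points are at mutual distance at least $1$. Then*
$$g_s(a,b)\asymp g_s(a,z)\,g_s(z,b).$$
*The constants depend only on $R,N,M,\rho M_1,\kappa$ and the hyperbolicity constant.*

To obtain this from [KL], take the Dirichlet form $\int A\nabla\varphi\cdot\nabla\varphi$ on $L^2(d^{-2}dz)$ and the bounded potential $d^2(V_0+sV)$. The intrinsic metric is bi-Lipschitz to $k_\Omega$. The unit ball at $z$ has measure comparable to $d(z)^{N-2}$, and (3) is the required coercivity.

Let $B_a$ be the unit $k_\Omega$-ball about $a$, and put $\phi^s_a=\mathcal G_s1_{B_a}$. Then $\|\phi_a^s\|_{L^2(\mathfrak m)}\le C$. The local maximum estimate, Harnack's inequality and the local lower bound for Green functions give
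$$\phi_a^s(b)\asymp1\ \text{ if }k_\Omega(a,b)\le R,\qquad\phi^s_a(b)\asymp g_s(a,b)\ \text{ if }k_\Omega(a,b)\ge1 .$$
In particular, $\phi^s_a(b)\asymp\phi^s_b(a)$. Moving either point a bounded distance changes $\phi^s_a(b)$ by a bounded factor. Ancona's inequality becomes
$$\phi^s_a(b)\asymp\phi^s_z(a)\,\phi^s_z(b)\quad\text{if $z$ is within distance $R$ of a geodesic }[a,b]. \tag{13}$$

By Harnack's inequality, the balls $B_x$ and $B_y$ contribute $O(1)$ to (11). Hence
$$1+\Lambda'(s)\asymp1+\int\frac{\phi^s_x(z)\,\phi^s_y(z)}{\phi^s_x(y)}\,W(z)\,d\mathfrak m(z). \tag{14}$$
The right side is finite, which justifies (11) by dominated convergence.

Choose points $x_1,\dots,x_n$ at unit spacing along the whole of a geodesic $[x,y]$. Given $z$, let $x_j$ be the nearest of them. By hyperbolicity, $x_j$ is within a bounded distance of every geodesic from $z$ to a point of $[x,y]$. So (13) gives
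$$\frac{\phi^s_x(z)\,\phi^s_y(z)}{\phi^s_x(y)}\asymp\phi^s_{x_j}(z)^2,\qquad\phi^s_{x_i}(z)\asymp\phi^s_{x_j}(x_i)\,\phi^s_{x_j}(z)\quad\text{for all }i .$$
The balls $B_{x_i}$ have bounded overlap, so
$$c\le\sum_i\phi^s_{x_j}(x_i)^2\le C\|\phi^s_{x_j}\|_{L^2(\mathfrak m)}^2\le C.$$
Thus the quotient in (14) is comparable to $\sum_i\phi^s_{x_i}(z)^2$, and
$$1+\Lambda'(s)\asymp1+\sum_i\big\|W^{1/2}\phi^s_{x_i}\big\|^2_{L^2(\mathfrak m)}. \tag{15}$$

Finally, the resolvent identity $\phi_a^s=\phi_a^{s'}+(s'-s)\,\mathcal G_s(W\phi_a^{s'})$ gives
$$\|W^{1/2}\phi^s_a\|\le(1+\rho M_1/\kappa)\,\|W^{1/2}\phi^{s'}_a\| .$$
Together with (15), this proves (12). ∎

## 5. Proof of Proposition 3 in case (P)

We prove $|\Lambda''(s)|\le C\Lambda'(s)$ on $[0,\rho]$, which implies (12) by Gronwall's lemma. The quantities $\Lambda'$ and $-\Lambda''$ are the mean and variance of an additive functional of a Markov bridge. We bound the variance by showing that the bridge decorrelates across time scales.

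Translate and rescale so that $y=(0,0)$ and $x=(z_0,1)$, with $|z_0|\le R$. Then $V$ is bounded for $0\le t\le 1$, and still $V\le M_1/t$. No constant below depends on $\sup V$ or on $s$.

Write $\Gamma=G^{sV}$ and $M_2=\rho M_1$. Aronson's estimates [Ar] and comparison give constants $a,b>0$ such that
$$c\Big(\frac{t'}t\Big)^{M_2}e^{-b|z-z'|^2/(t-t')}\le(t-t')^{N/2}\,\Gamma(z,t;z',t')\le Ce^{-a|z-z'|^2/(t-t')}. \tag{16}$$
Put
$$f_t(z)=\Gamma(z,t;y),\qquad g_t(z)=\frac{\Gamma(x;z,t)}{\Gamma(x;y)},\qquad\pi_t=f_tg_t,\qquad m(t)=\int f_t .$$
Each $\pi_t$ is a probability density. Since $L$ conserves mass, $(t'/t)^{M_2}m(t')\le m(t)\le m(t')$ for $t'<t$.

**Step 1: bounds for $f_t$.** Let $U(t)=m(t)^{-1}\int f_t\,e^{a|z|^2/2t}dz$. By (16), the inequality $|z|^2\le2|z-z'|^2+2|z'|^2$, and Cauchy–Schwarz,
$$U(4t)\le\frac C{m(t)}\int f_t(z')\,e^{a|z'|^2/4t}dz'\le C\,U(t)^{1/2}.$$
Since $V$ is bounded, $U(t)$ stays bounded as $t\to0$. Iterating from $4^{-n}t$ and letting $n\to\infty$ gives $U\le C^2$. In particular, half the mass of $f_t$ lies in a ball $|z|\le C\sqrt t$. Applying (16) between the times $t/2$ and $t$ now gives
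$$c\,e^{-b_1|z|^2/t}\le\frac{t^{N/2}f_t(z)}{m(t)}\le C\,e^{-a|z|^2/2t}\qquad(0<t\le1). \tag{17}$$

**Step 2: bounds for $g_t$.** Let $S(t)=\sup_zm(t)g_t(z)e^{-a|z|^2/8t}$. By (16) and (17), $S\le C$ on $[\frac18,\frac12]$. Also
$$g_{t/4}(z)\le Ct^{-N/2}\int e^{-a|z-z'|^2/t}g_t(z')\,dz' .$$
The region $|z'|\le r\sqrt t$ contributes at most $C_r/m(t)$, by (17) and $\int f_tg_t=1$. Outside it we use
$$e^{a|z'|^2/8t}\le e^{-ar^2/8}\,e^{a(|z|^2+|z-z'|^2)/2t}.$$
This gives $S(t/4)\le C_r+Ce^{-ar^2/8}S(t)$. Fixing $r$ large, we conclude that
$$m(t)g_t(z)\le Ce^{a|z|^2/8t},\qquad\pi_t(z)\le Ct^{-N/2}e^{-a|z|^2/4t}\qquad(0<t\le\tfrac12). \tag{18}$$

So half the mass of $\pi_t$ lies in a ball $|z|\le C\sqrt t$. By (17), the integral of $m(t)g_t$ over this ball is at least $ct^{N/2}$. For $K\ge2$, (16) then gives
$$m(t)\,g_{t/K}(z')\ge c_K\,e^{-4b|z'|^2/t}. \tag{19}$$

**Step 3: decorrelation.** Let $(Z_t)_{0<t<1}$ be the Markov process whose density at times $t_1<\dots<t_n$ is
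$$f_{t_1}(z_1)\prod_{i<n}\Gamma(z_{i+1},t_{i+1};z_i,t_i)\,g_{t_n}(z_n).$$
We claim that there are $K$ and $\vartheta<1$ such that, for $t\le\frac12$ and $t'=t/K$, any two square integrable functions of $Z_{t'}$ and of $Z_t$ have correlation at most $\vartheta$.

With respect to $\Pi=\pi_{t'}\otimes\pi_t$, the pair $(Z_{t'},Z_t)$ has density
$$k(z',z)=\frac{\Gamma(z,t;z',t')}{g_{t'}(z')f_t(z)} .$$
By (16)–(19), the two conditional densities satisfy
$$k\,\pi_t(z)\le C_Kt^{-N/2}\exp\frac{-a|z-z'|^2+a|z|^2/8+4b|z'|^2}t,$$
$$k\,\pi_{t'}(z')\le C_Kt^{-N/2}\exp\frac{-Ka|z'|^2/2+b_1|z|^2}t .$$
Choose $\eta>0$ small, so that the first is at most $C_Kt^{-N/2}e^{-c(|z|^2+|z'|^2)/t}$ when $|z'|\le\eta|z|$. Then fix $K$ large, so that the second obeys such a bound when $|z'|>\eta|z|$.

The measure $k^2\,d\Pi$ has as its density the product of the two conditional densities. In each region, bound one factor as above and integrate the other to at most $1$. We find a fixed $r$ such that, with $B=B(0,r\sqrt t)$,
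$$\int_{(B\times B)^c}(1+k^2)\,d\Pi\le\tfrac1{64}. \tag{20}$$
On $B\times B$, (16)–(18) give $k\ge c_0>0$.

Let $\varphi(Z_{t'})$ and $\chi(Z_t)$ have mean $0$, variance $1$ and correlation $\varrho$. Put $\sigma=\frac12\int_B(\varphi^2\pi_{t'}+\chi^2\pi_t)$. By Cauchy–Schwarz and (20), we have $\varrho\le\sigma+\frac18$. Since $\int\varphi\chi\,d\Pi=0$, we also have $|\int_{B\times B}\varphi\chi\,d\Pi|\le\frac18$. Hence
$$1-\varrho=\tfrac12\int(\varphi-\chi)^2k\,d\Pi\ge\tfrac{c_0}2\int_{B\times B}(\varphi-\chi)^2d\Pi\ge c_0\big(\tfrac{63}{64}\sigma-\tfrac18\big).$$
Considering $\sigma\le\frac12$ and $\sigma>\frac12$ separately gives $\varrho\le\max(\frac58,1-\frac{c_0}4)$. This proves the claim.

**Step 4: the variance.** The claim says that conditional expectation between the times $t/K$ and $t$ has norm at most $\vartheta$ on functions of mean zero. By the Markov property these operators compose. So, for some $\omega>0$, correlations between any two times $t'<t<1$ are at most $C(t'/t)^\omega$ in absolute value.

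Put $X_t=V(Z_t,t)$. By (11) and a second use of the resolvent identity,
$$\Lambda'(s)=\int_0^1\mathbb EX_t\,dt,\qquad-\Lambda''(s)=\int_0^1\!\!\int_0^1\operatorname{Cov}(X_t,X_{t'})\,dt\,dt' .$$
Let $w(t)=(t\,\mathbb EX_t)^{1/2}$. Since $0\le X_t\le M_1/t$, we have $\operatorname{Var}X_t\le M_1w(t)^2/t^2$. Young's convolution inequality in the variable $\log t$ gives
$$|\Lambda''(s)|\le C\iint_{t'<t}\Big(\frac{t'}t\Big)^\omega w(t)w(t')\,\frac{dt}t\frac{dt'}{t'}\le C\int_0^1w(t)^2\,\frac{dt}t=C\Lambda'(s).$$
This completes the proofs of Proposition 3 and Theorem A. ∎

## 6. The fine trace and removable sets

Assume (E). Let $K_\xi$ be the Martin kernel of $L$ on its minimal Martin boundary. This boundary is the Gromov boundary of $\Omega$ [A2, KL], which is $\partial\Omega$ for bounded Lipschitz and NTA domains. The map $\mu\mapsto K\mu=\int K_\xi\,d\mu$ is an order isomorphism from finite positive measures onto nonnegative $L$-harmonic functions.

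By the Riesz decomposition, the least $L$-harmonic majorant of a moderate solution $v$ is $v+G\psi(v)$. Write it as $K\mu_v$.

Let $u$ be a solution and let $h\ge0$ be $L$-harmonic. Let $R_uh$ be the largest solution of $(L+\Phi(u))w=0$ below $h$. It is the decreasing limit of $H^u_jh$, where $H_j^u$ solves the Dirichlet problem for $L+\Phi(u)$ in an exhaustion $D_j$. Hence $R_uK\mu=\int R_uK_\xi\,d\mu$.

Following [DK], the *fine trace* of $u$ is the pair
$$\Gamma_u=\{\xi:R_uK_\xi=0\},\qquad\nu_u=\sup\{\mu_v|_{\Gamma_u^c}:v\le u,\ v\text{ moderate}\}.$$
Thus $\xi\in\Gamma_u$ exactly when $\Phi(u)$ has almost surely infinite integral along the diffusion conditioned to exit at $\xi$. Dynkin and Kuznetsov use $\psi'(u)$ in place of $\Phi(u)$, which gives the same set when $\psi$ is convex and doubling.

**Corollary B (precise form).** *Two solutions satisfy $u_1\le u_2$ if and only if $\Gamma_{u_1}\subset\Gamma_{u_2}$ and $\nu_{u_1}\le\nu_{u_2}$ outside $\Gamma_{u_2}$.*

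*Proof.* Necessity follows from the definitions. We prove sufficiency.

A moderate solution $v\le u_2$ is a supersolution for $L+\Phi(u_2)$, and $G\psi(v)$ is a potential. Hence $R_{u_2}K\mu_v\le v$, and
$$\int R_{u_2}K_\xi(x_0)\,d\mu_v(\xi)\le u_2(x_0).$$
These solutions $v$ form a directed family. Choose an increasing sequence $v_j$ in it along which the integral tends to its supremum. The integrand is positive outside $\Gamma_{u_2}$, so $\mu_{v_j}\uparrow\nu_{u_2}$ there.

Now let $v\le u_1$ be moderate, and put $z=(v-u_2)^+$. Since $\Phi$ is nondecreasing, $(L+\Phi(u_2))z\le0$. Let $K\sigma$ be the least $L$-harmonic majorant of $z$. From
$$z\le(v-v_j)^+\le K(\mu_v-\mu_{v_j})^++G\psi(v_j)$$
we get $\sigma\le(\mu_v-\mu_{v_j})^+$. Outside $\Gamma_{u_2}$ we have $\mu_v\le\nu_{u_1}\le\nu_{u_2}$. Letting $j\to\infty$ shows that $\sigma$ is carried by $\Gamma_{u_2}$. Therefore $z\le R_{u_2}K\sigma=0$, that is, $v\le u_2$. Theorem A now gives $u_1\le u_2$. ∎

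**Corollary 4.** *Let $\Omega$ be a bounded Lipschitz domain, $L=-\Delta$, and let $\psi$ be convex and satisfy (2). For a compact set $F\subset\partial\Omega$, the following are equivalent.*

1. *There is a nonzero solution vanishing continuously on $\partial\Omega\setminus F$.*
2. *$F$ carries a nonzero finite measure $\mu\ge0$ with $\int_\Omega\psi(K\mu)\min(1,G(x_0,\cdot))<\infty$.*

*Proof.* Ancona and Marcus [AM, §1.4] prove that statement 2 is equivalent to the existence of a *moderate* solution as in statement 1. Their hypothesis is the bound $\Phi(u)\le C\operatorname{dist}(\cdot,F)^{-2}$, for all compact $F\subset\partial\Omega$ and all solutions vanishing on $\partial\Omega\setminus F$. It follows from Lemma 1 applied to the zero extension of $u$. By Theorem A, every nonzero solution dominates a nonzero moderate one. ∎

## 7. Proof of Theorem C

We join a comb to a rectangle through very small windows. Harnack's inequality across the windows restricts the growth of positive harmonic functions in the comb. The Keller–Osserman bound ensures that the windows contribute little to solutions of the nonlinear equation.

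### 7.1 The domain

Put
$$\gamma=\frac2{q-1},\qquad\alpha=\min\Big(\frac12,\frac\gamma{9N+3}\Big),\qquad\ell=\frac{\gamma-\alpha}\pi\log m .$$
Here $m$ is a large integer depending on $N$ and $q$. In particular, we require $\ell\ge3$ and $(\ell+1)/m\le\frac14$. Points of the plane are written $(x,y)$.

Let $\mathcal I_0=\{(0,1)\}$. Divide each $I\in\mathcal I_k$ into $m$ equal open intervals. Call the leftmost one $I^*$. The other $m-1$ are the *children* of $I$, and all these children together form $\mathcal I_{k+1}$. Thus $|I|=m^{-k}$ for $I\in\mathcal I_k$.

For any interval $J$, put $T_J=J\times(0,\ell|J|)$. The comb $\Omega^+$ is $T_{(0,1)}$ with the closed vertical sides of all $T_I$, $I\in\bigcup_k\mathcal I_k$, removed. Let $\Omega^-=(-1,2)\times(-1,0)$.

For $I\in\mathcal I_k$, the *window* $H_I\subset\mathbb R\times\{0\}$ is the open interval concentric with $I^*$ of length $\delta_k|I^*|$. Here
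$$\delta_k=\delta_0\,m^{-3\alpha k},$$
and $\delta_0\le\frac12$ will be chosen last. Put
$$\Omega_2=\Omega^+\cup\Omega^-\cup\bigcup_IH_I .$$

If $N=2$, let $\Omega=\Omega_2$. If $N>2$, choose $0\le\zeta\in C_c^\infty(\mathbb R^{N-2})$ with $\int\zeta=1$ and $\int|\Delta\zeta|\le\delta_0$. Let $\Omega=\Omega_2\times Q$, where $Q$ is a ball containing the $1$-neighbourhood of $\operatorname{supp}\zeta$.

Let $P_I$ be $T_I$ minus the closed rectangles $\overline{T_J}$ of its children $J$. The pieces $P_I$ are similar polygons, and their closures cover $\Omega^+$. From a point of $P_I$, travel to the midpoint of the top of $T_I$, then to that of its parent, and so on until reaching $P_{(0,1)}$. The scales grow geometrically, so this gives John curves in $\Omega^+$. The rectangle $\Omega^-$ is attached through the first window. Hence $\Omega_2$, and with it $\Omega$, is a John domain.

Every ball of radius $r\le1$ centred on $\partial\Omega$ contains a flat $(N-1)$-dimensional disc of radius $cr$ disjoint from $\Omega$. It is supplied by an outer wall, a slit, or a segment of some $I^*\setminus H_I$. Thus the complement satisfies the capacity density condition, and Hardy's inequality holds [A1].

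### 7.2 The solution

Let $D_n$ and $D_n^+$ be obtained from $\Omega_2$ and $\Omega^+$ by removing the squares $\overline I\times[0,m^{-n}]$, $I\in\mathcal I_n$. These are polygonal domains with finitely many slits. Let
$$S_n=\bigcup_{I\in\mathcal I_n}I\times\{m^{-n}\},\qquad t_n=m^{\gamma(n-1)}.$$
Let $u_n$ solve $\Delta u=u^q$ in $D_n$, with boundary data $t_n|\sin(\pi m^nx)|$ on $S_n$ and zero elsewhere.

*Upper bound.* Lemma 1, applied to the zero extension, gives $u_n\le C\operatorname{dist}(\cdot,S_n)^{-\gamma}$. Let $I\in\mathcal I_k$ with $k<n$. Then $u_n\le Cm^{\gamma(k+1)}$ on $H_I$ and at all heights $y\ge\ell m^{-k-1}$. The maximum principle extends this bound to $T_{I^*}$.

Hence a subsequence of $u_n$ converges to a solution $u$ in $\Omega_2$ with
$$u\le C\,m^{\gamma(k+1)}\quad\text{on }P_I\cup H_I,\ I\in\mathcal I_k. \tag{21}$$
The constant does not depend on $\delta_0$. In particular, $u$ is bounded in each $D_n^+$. By barriers, it tends to zero on $\partial D_n^+$, except on $S_n$, on the windows, and possibly at finitely many corners.

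*Lower bound.* We show by downward induction on $k\le n$ that
$$u_n\ge t_k|\sin(\pi m^kx)|\quad\text{on }S_k. \tag{22}$$
Assume this for $k+1$, and rescale $I\in\mathcal I_k$ to $(0,1)$. Since $t_{k+1}^{q-1}=m^{2k}$, the function $z=\min(1,u_n/t_{k+1})$ satisfies $\Delta z\le z$ in the rescaled variables.

Put $\mu=(\pi^2m^2+1)^{1/2}$. Above each child, for $1/m\le y\le\ell/m$, comparison gives
$$z\ge|\sin(\pi mx)|\,\frac{\sinh(\mu(\ell/m-y))}{\sinh(\mu(\ell-1)/m)} .$$
So $z\ge ce^{-\pi\ell}$ on the disc of radius $1/(4m)$ centred above the child's midpoint at height $(\ell-1)/m$. In this argument $c$ denotes absolute constants.

Apply the weak Harnack inequality along chains of boundedly many discs of radius comparable to $1/m$. This gives $z\ge ce^{-\pi\ell}$ on $[\frac14,\frac34]\times\{(\ell+1)/m\}$. Comparison and Hopf's lemma in the rectangle $(0,1)\times((\ell+1)/m,2)$ then give
$$z(x,1)\ge ce^{-\pi\ell}\sin\pi x .$$
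Since $ce^{-\pi\ell}t_{k+1}=cm^\alpha t_k\ge t_k$ for large $m$, (22) follows.

Taking $k=0$ and $o=(\frac12,1)$, we obtain
$$u(o)\ge m^{-\gamma}. \tag{23}$$
We regard $u$ as a solution in $\Omega$ that is independent of the last $N-2$ variables.

### 7.3 Harmonic measure in the comb

Let $g$ be the Green function of $\Omega^+$ with pole $o$, extended by zero. For $k\ge1$, let $\tau_k$ be its supremum on $\bigcup_{I\in\mathcal I_{k-1}}I\times(0,\ell m^{-k}]$.

If $I\in\mathcal I_k$, then $g$ is subharmonic and at most $\tau_k$ in $T_I$, and it vanishes on the bottom and sides. At heights up to $\ell|I|/m$, the harmonic measure of the top of $T_I$ is at most $Ce^{-\pi\ell}\ell/m$. For large $m$, therefore,
$$\tau_{k+1}\le m^{-1-\gamma+2\alpha}\,\tau_k .$$
Now fix $m$. From here on, constants $C$ may depend on $m$, but not on $\delta_0$ or $n$.

By (21) and $2\alpha\le1$, the product $gu$ is uniformly bounded on all $P_I$ with $I\ne(0,1)$. Hence
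$$\int_{\Omega^+}gu\le C. \tag{24}$$

Let $\omega_n$ be the harmonic measure of $D_n^+$ at $o$, for $n\ge1$. The Green function of $D_n^+$ is at most $g$. In the square standing on a component of $S_n$, or on $I^*$, it is harmonic and vanishes on three sides. Estimating its normal derivative there gives
$$\frac{d\omega_n}{dx}\le Cm^{-(\gamma-2\alpha)n}\ \text{ on }S_n,\qquad\frac{d\omega_n}{dx}\le Cm^{-(\gamma-2\alpha)k}\ \text{ on }H_I\ \ (I\in\mathcal I_k,\ k<n). \tag{25}$$

### 7.4 Moderate minorants are small

Let $v\le u$ be a solution in $\Omega$ with a positive harmonic majorant $h$. Let $\bar v$ and $\bar h$ be their averages against $\zeta$ in the last $N-2$ variables. If $N=2$, put $\bar v=v$ and $\bar h=h$.

Then $\bar v\le\min(u,\bar h)$ and $\Delta\bar v\ge-\delta_0u$ in $\Omega_2$. The windows of generation $k$ have total length at most $\delta_k$. So the maximum principle in $D_n^+$, with (21), (24) and (25), gives
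$$\bar v(o)\le C\delta_0+C\sum_{k\ge0}m^{2\alpha k}\delta_k+\int_{S_n}\bar v\,d\omega_n\le C\delta_0+\int_{S_n}\bar v\,d\omega_n. \tag{26}$$
We show that the last integral tends to zero.

First,
$$\int_0^1\bar h(x,-y)\,dx\le C_h\qquad(0<y<\tfrac14). \tag{27}$$
To see this, let $D=(-\frac12,\frac32)\times(-\frac12,0)\times Q'$, where $Q'$ is a ball with $\operatorname{supp}\zeta\subset Q'\Subset Q$. The last factor is omitted if $N=2$. The translates $h(\cdot-ye_2)$ are positive and harmonic near $\overline D$, and uniformly bounded at a fixed point of $D$. The harmonic measure of $D$ at that point dominates a multiple of surface measure on $[0,1]\times\{0\}\times\operatorname{supp}\zeta$. This proves (27).

Next, the gradient estimate for positive harmonic functions gives $|\nabla\log\bar h|\le N/\operatorname{dist}(\cdot,\partial\Omega_2)$. Let $x\in I\in\mathcal I_n$ be at distance at least $\delta_n|I|$ from the ends of $I$. Join $(x,m^{-n})$ to $(x,-m^{-n})$ in three stages.

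1. Move horizontally to the point above the midpoint of $I$. This has quasihyperbolic length at most $\log(1/\delta_n)+C$.
2. Go to the point at height $|I^*|$ above the centre of $H_I$, and descend vertically through the window to depth $|I^*|$. This has length at most $2\log(1/\delta_n)+C$.
3. Go to $(x,-m^{-n})$ inside $\Omega^-$. This has length at most $C$.

Therefore
$$\bar h(x,m^{-n})\le C\,\delta_n^{-3N}\,\bar h(x,-m^{-n}).$$
The remaining points of $S_n$ have total length at most $2\delta_n$, and there $\bar v\le Cm^{\gamma n}$ by (21). Using (25) and (27), we get
$$\int_{S_n}\bar v\,d\omega_n\le C\,m^{-(\gamma-2\alpha)n}\big(C_h\,\delta_n^{-3N}+\delta_n\,m^{\gamma n}\big).$$
The right side tends to zero, because $\gamma-2\alpha-9N\alpha>0$ and $\delta_nm^{2\alpha n}\to0$.

By (26), every moderate solution $v\le u$ satisfies $\bar v(o)\le C\delta_0$, with $C$ independent of $v$ and $\delta_0$. Choose $\delta_0$ so that $C\delta_0<m^{-\gamma}$. If moderate solutions $v_j$ increased to $u$, then $\bar v_j(o)\to u(o)$, which contradicts (23). Hence $u$ is not σ-moderate. ∎
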